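\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\olo}{\mathcal{O}}
\newcommand{\act}{\mathfrak{a}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ding}{\operatorname{Ding}}
\newcommand{\Mor}{\operatorname{Mor}}
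\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title{Spectral invariants and test configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $K$-stability of a Fano manifold is detected by Hamiltonian Floer theory. The Ding invariant of every test configuration equals the mean value of the Hamiltonian generating its monodromy, minus the asymptotic spectral invariant of that Hamiltonian. The spectral invariant can be taken in a fixed factor of quantum cohomology, the one corresponding to the conifold critical value of a mirror Landau-Ginzburg potential. The main step is a non-vanishing theorem for Gromov-Witten counts of sections of a test configuration.

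As an application, the skeleton of the complement of an anticanonical $\Q$-divisor, with arbitrary singularities, is superheavy if and only if the divisor is log canonical.
\end{abstract}

\section{Introduction and main results}

\subsection{$K$-stability and mirror symmetry for Fano manifolds}

A Fano manifold $X$ admits a K\"ahler-Einstein metric precisely when it is $K$-polystable \cite{Berman, CDS, Tian}. Mirror symmetry predicts that $X$ also has a Landau-Ginzburg (LG) potential $W$, whose Jacobian ring is the quantum cohomology of $X$. Scarpa and Stoppa (\cite{ScarpaStoppa}, Section 1.7) asked what becomes of $K$-stability under this correspondence.

Stoppa \cite{StoppaLarge} wrote the Donaldson-Futaki invariant of suitable test configurations as a residue pairing on the mirror of their total space. He found examples in which, in a large complex structure limit, a single critical point accounts for the whole invariant. In \cite{StoppaToric} he compared the invariant of a toric test configuration with formal invariants of a compactified mirror. That comparison allows any polarisation, but it assumes a stationary phase formula and involves error terms.

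Here we prove an exact formula, for all Fano manifolds and all their anticanonical test configurations. It shows that one critical value of the mirror of $X$ governs all test configurations at once. Since a LG model is not available in general, we phrase the result in terms of two objects which a mirror is required to compute, namely quantum cohomology and the quantum period.

\subsection{Main results}

Let $X$ be a Fano manifold of dimension $n$, and let $QH = (H^{\ev}(X,\C), *)$ be its even small quantum cohomology, with Novikov variables set to $1$. The \emph{quantum period} and the \emph{conifold value} of $X$ are
\begin{equation*}
G_X(t) = 1 + \sum_{\beta\neq 0} \bra [\mathrm{pt}]\,\psi^{c_1\cdot\beta - 2}\ket^X_{\beta}\; t^{c_1\cdot\beta}, \qquad T = \limsup_{t\to+\infty} \frac{\log |G_X(t)|}{t}.
\end{equation*}
By the quantum differential equation, $G_X$ is entire and $T < \infty$. If $X$ has a mirror Laurent polynomial $W$ with nonnegative coefficients, whose Newton polytope has the origin in its interior, then $T$ is the critical value $\min_{\R^n_{>0}} W$ (see \cite{GalkinIritani, GHIKLS}). We denote by $e_{\con}\in QH$ the idempotent which projects onto the generalised $T$-eigenspace of $c_1(X)*$. It is nonzero by Theorem \ref{SectionsThm} below.

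Fix a K\"ahler form $\omega \in c_1(X)$. Following Entov and Polterovich \cite{EPrigid}, a nonzero idempotent $e$ defines a \emph{partial symplectic quasi-state}
\begin{equation*}
\zeta_e(F) = \lim_{k\to\infty} \frac{c(e, kF)}{k}, \qquad F\in C^0(X),
\end{equation*}
where $c(e,-)$ is the Floer spectral invariant (see Section \ref{SpectralSec}). We write $\zeta = \zeta_1$ and $\zeta_{\con} = \zeta_{e_{\con}}$. For a bounded upper semicontinuous function $H$, we let $\zeta_e(H)$ be the infimum of $\zeta_e(F)$ over continuous $F \geq H$, and we write $\overline{H}$ for the mean value of $H$ with respect to the symplectic volume.

Let $\pi\colon(\cX,\cL)\to\PP^1$ be a compactified normal semiample test configuration for $(X,-K_X)$. Write $\tau$ for the coordinate on the base, and set $s = -\log|\tau|^2$.

\begin{definition}
A \emph{ray} is a smooth family $(\varphi_s)_{s\geq0}$ of functions on $X$, of at most linear growth in $s$, such that $\omega_s = \omega + dd^c\varphi_s$ is K\"ahler and $\Phi(x,\tau) = \varphi_s(x)$ satisfies $\omega + dd^c\Phi\geq0$. It is \emph{compatible} with $(\cX,\cL)$ if the corresponding metric on the pullback of $-K_X$ extends to a locally bounded metric on $\cL$ across the central fibre.

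Let $f_s$ be the Moser isotopy, with $f_s^*\omega_s = \omega_0$. The functions $H_s = -\dot\varphi_s\circ f_s$ on $(X,\omega_0)$ decrease to a bounded function $H$ as $s\to\infty$ (Lemma \ref{RayLem}). We call $H$ the \emph{Hamiltonian} of the ray.
\end{definition}

Compatible rays always exist, for example by pulling back a Fubini-Study metric. The time one flow of $H_s$ is the symplectic monodromy of $\cX$ around the circle $|\tau|^2 = e^{-s}$. Recall that the Ding invariant is a difference $\Ding = L^{\NA} - E^{\NA}$, where $L^{\NA}$ is defined by a log canonical threshold and $E^{\NA}$ is an intersection number (see Section \ref{DingSec}).

\begin{thm}\label{MainThm}
Let $X$ be a Fano manifold, $(\cX,\cL)$ a test configuration for $(X,-K_X)$, and $H$ the Hamiltonian of any compatible ray. Then
\begin{equation*}
\zeta_{\con}(H) = \zeta(H) = -L^{\NA}(\cX,\cL),
\end{equation*}
and
\begin{equation*}
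\Ding(\cX,\cL) = \overline{H} - \zeta_{\con}(H).
\end{equation*}
\end{thm}

For special test configurations the Ding and Donaldson-Futaki invariants agree \cite{Berman}. Ding semistability and polystability are equivalent to their $K$-counterparts \cite{Fujita}. So Theorem \ref{MainThm} has the following immediate consequence.

\begin{cor}
A Fano manifold is $K$-semistable if and only if $\zeta_{\con}(H)\leq\overline{H}$ for the Hamiltonians of all its test configurations. It admits a K\"ahler-Einstein metric if and only if, in addition, the only ample test configurations giving equality are products.
\end{cor}

\begin{exm}
Let $X$ be toric, with momentum map $\mu\colon X\to P^{\circ}$ onto the reflexive polytope. For the toric test configuration given by a convex piecewise linear function $f$, a toric ray has $H = f\circ\mu$. The fibre $\mu^{-1}(0)$ is superheavy \cite{EPrigid}, so $\zeta(H) = f(0)$. We recover the known formula $\Ding = \overline{f} - f(0)$. The point $0$ is the tropicalisation of the critical points of $W$, and $X$ is $K$-semistable exactly when this point is the barycentre of $P^{\circ}$. Theorem \ref{MainThm} is the form taken by this criterion when there is no torus action.
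\end{exm}

The proof of Theorem \ref{MainThm} rests on a statement about the Gromov-Witten theory of the total space. We say that $(\cX,\cL)$ is \emph{snc} if $\cX$ is smooth and dominates $X\times\PP^1$, the central fibre $\cX_0$ is reduced with simple normal crossings, and $\cL$ is relatively ample. Then $\cD = \cL + K_{\cX/\PP^1}$ is a $\Q$-divisor supported on $\cX_0$. For $d\in\Q$ and $\alpha,\gamma\in QH$ consider the finite sum of genus zero invariants
\begin{equation*}
S_d(\alpha,\gamma) = \sum_{\cD\cdot\sigma = d} \bra i_*\alpha, i_*\gamma\ket^{\cX}_{\sigma}.
\end{equation*}
Here $\sigma$ runs over curve classes of degree one over $\PP^1$, and $i$ is the inclusion of the fibre at infinity.

\begin{thm}\label{SectionsThm}
Let $(\cX,\cL)$ be an snc test configuration for a Fano manifold. Then $S_d = 0$ for $d < L^{\NA}(\cX,\cL)$. For $d = L^{\NA}(\cX,\cL)$ there are $\alpha,\gamma\in QH$ with $S_d(\alpha, e_{\con}*\gamma)\neq0$.
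\end{thm}

\begin{rmk} We add some comments on these statements and on earlier work.
\begin{itemize}
\item[$(i)$] For product test configurations $H$ generates a loop. Shelukhin \cite{Shelukhin} identified the Futaki invariant with the mixed action-Maslov invariant of this loop, which is computed by spectral invariants \cite{EPrigid}. In that case sections are counted by Seidel's invertible element \cite{Seidel}. A degeneration has no inverse, and the section count need not be invertible, so Theorem \ref{SectionsThm} requires a different argument.
\item[$(ii)$] If $T$ is a simple eigenvalue of $c_1(X)*$, then $\overline{H}_s - \zeta_{\con}(H_s)$ is, up to normalisation, a Calabi quasimorphism \cite{EPsemisimple} evaluated on the monodromy.
\item[$(iii)$] The functional $\zeta_{\con}$ depends only on the symplectic manifold. The complex structure enters by selecting the Hamiltonians to be tested. It must enter somewhere, since $K$-stability is not deformation invariant.
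\item[$(iv)$] We only treat the anticanonical polarisation. We do not construct a stability notion for compactified LG models, which is also sought in \cite{StoppaToric}.
\end{itemize}
\end{rmk}

\subsection{Application to skeleta}

Let $\Delta = \frac1r\operatorname{div}(\varsigma)$, with $0\neq\varsigma\in H^0(X,-rK_X)$. Using a metric on $-K_X$ with curvature $\omega$, set $\rho = -\frac1r\log|\varsigma|^2$. Then $d^c\rho$ is a Liouville form for $\omega$ on $X\setminus\Delta$. Define the radial coordinate $R_{\Delta}\colon X\to[0,1]$ by declaring that $-\log R_{\Delta}(x)$ is the time taken by the Liouville flow to carry $x$ to $\Delta$. The \emph{skeleton} of $X\setminus\Delta$ is $\{R_{\Delta} = 0\}$. A closed set $\Sigma$ is \emph{superheavy} if $\zeta(F)\leq\max_{\Sigma}F$ for all continuous $F$.

\begin{thm}\label{SkeletonThm}
For every effective $\Q$-divisor $\Delta\sim_{\Q}-K_X$ on a Fano manifold,
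\begin{equation*}
\zeta(R_{\Delta}) = \zeta_{\con}(R_{\Delta}) = \max\{0,\, 1-\lct(X,\Delta)\}.
\end{equation*}
In particular, the skeleton of $X\setminus\Delta$ is superheavy if and only if $(X,\Delta)$ is log canonical.
\end{thm}

Sufficient conditions for the rigidity of such skeleta, and of their neighbourhoods, were given by Borman, Sheridan and Varolgunes \cite{BSV} for normal crossing divisors, and by Gathercole \cite{Gathercole} for a class of more singular divisors. Theorem \ref{SkeletonThm} allows all singularities and includes the converse. In a local setting, McLean \cite{McLean} recovered the log canonical threshold of an isolated hypersurface singularity from the Floer cohomology of its monodromy.

\begin{exm}
If $C\subset\PP^2$ is the Fermat conic and $\Delta = \frac32C$, the skeleton for the Fubini-Study metric is $\R\PP^2$ and $\zeta(R_{\Delta}) = \frac13$. With coefficients in $\Z/2$, however, $\R\PP^2$ is superheavy \cite{EPrigid}. So our theorems can fail for coefficients of positive characteristic.
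\end{exm}

Section \ref{BackSec} collects background. Section \ref{AlgSec} proves the algebraic non-vanishing result behind Theorem \ref{SectionsThm}. Section \ref{FloerSec} relates it to Floer theory, and the proofs are completed in Section \ref{CompletionSec}.

\section{Some background}\label{BackSec}

\subsection{The Ding invariant}\label{DingSec}

We follow \cite{BHJ1}, Sections 6 and 7. A test configuration defines a function $\phi$ on divisorial valuations of $X$. If $\cX$ dominates $X\times\PP^1$ and $\cX_0 = \sum_E E$ is reduced, then $\cL = -K_X + \sum_E\phi(v_E)E$, where $v_E$ is the restriction of $\operatorname{ord}_E$ to $\C(X)$. Writing $A_X$ for the log discrepancy, one sets
\begin{equation*}
L^{\NA} = \inf_v\,\big(A_X(v) + \phi(v)\big), \qquad E^{\NA} = \frac{\cL^{n+1}}{(n+1)(-K_X)^n}.
\end{equation*}
Both are invariant under birational pullback and are multiplied by $k$ under normalised base change $\tau\mapsto\tau^k$. For an snc test configuration $K_{\cX/\PP^1} = K_X + \sum_E A_X(v_E)E$, and
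\begin{equation}\label{sncFormula}
\cD = \sum_E d_E E, \qquad d_E = A_X(v_E) + \phi(v_E), \qquad L^{\NA} = \min_E d_E.
\end{equation}
Adding $c\cX_0$ to $\cL$ adds $c$ to $L^{\NA}$ and subtracts $c$ from $H_s$. We call an snc test configuration \emph{normalised} if $L^{\NA} = 0$. Then $\cD\geq0$, and $d_{E_0} = 0$ for some component $E_0$.

Along a compatible ray the Monge-Amp\`ere energy is convex, with derivative $-\overline{H}_s$ and asymptotic slope $E^{\NA}$ \cite{Berman, BHJ2}. By monotone convergence,
\begin{equation}\label{MeanValue}
\overline{H} = -E^{\NA}(\cX,\cL).
\end{equation}

\subsection{Spectral invariants}\label{SpectralSec}

The manifold $(X,\omega)$ is monotone and simply connected, so classical Floer theory applies (see \cite{MS}, Chapter 12, and \cite{EPrigid}, Section 3). We use complex coefficients, and we adjoin a Novikov variable of degree $2$ and action $1$.

Let $K$ be a nondegenerate Hamiltonian, depending on $\vartheta\in\R/\Z$. A one-periodic orbit $x$ with a capping disc $v$ has action $\int K(\vartheta, x)\,d\vartheta + \int v^*\omega$. Its degree is the Fredholm index $\ind(v)$ of the Floer operator on the plane $v$ asymptotic to $x$. Signs are chosen so that, for a small Morse function, action and degree reduce to critical value and Morse index. Since $[\omega] = c_1(X)$, the \emph{reduced action}
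\begin{equation*}
\act(x) = \int K(\vartheta,x)\,d\vartheta + \int v^*\omega - \tfrac12\ind(v)
\end{equation*}
does not depend on $v$. So the chain group $CF_j(K)$ has as a basis the orbits of the parity of $j$, and the basis element $x$ has action $\act(x) + j/2$. A Floer trajectory $v$ from $x$ to $x'$, of energy $\cE(v)$, satisfies
\begin{equation}\label{TrajectoryFormula}
\cE(v) - \tfrac12\ind(v) = \act(x) - \act(x').
\end{equation}

The Piunikhin-Salamon-Schwarz (PSS) isomorphism identifies $QH$ with $HF_{2n}(K)$. For $0\neq\alpha\in QH$, the spectral invariant $c(\alpha,K)$ is the minimum, over cycles representing $\alpha$, of the largest action occurring in the cycle. It extends to continuous $K$, is natural under symplectomorphisms, and satisfies
\begin{gather*}
c(\alpha,K)\leq c(\alpha,K') + \max(K-K'), \qquad c(\alpha,0)\leq n,\\
c(\alpha*\gamma, K\#K')\leq c(\alpha,K) + c(\gamma,K').
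\end{gather*}
From now on $e$ denotes $1$ or $e_{\con}$. Both are preserved by symplectomorphisms. The sequence $c(e,kF)$ is subadditive, so for any unbounded set $I$ of positive integers
\begin{equation}\label{Fekete}
\zeta_e(F) = \inf_{k\in I}\, c(e,kF)/k.
\end{equation}
By Dini's theorem, $\zeta_e(F_s)\to\zeta_e(F)$ if continuous functions $F_s$ decrease to a bounded function $F$.

\subsection{The Hamiltonian of a ray}

Write $\tau = \exp(-s/2 + 2\pi\sqrt{-1}\,\vartheta)$, and normalise $d^c$ so that $d^cs = -d\vartheta$. Then $d^c\Phi = d^c_X\varphi_s - \dot\varphi_s\,d\vartheta$. The isotopy $f_s$ is generated by the vector field whose contraction with $\omega_s$ is $-d^c_X\dot\varphi_s$. Pulling back by $(x,\tau)\mapsto(f_s(x),\tau)$ therefore turns $\Omega = \omega + dd^c\Phi$ into
\begin{equation}\label{Coupling}
\Omega = \omega_0 + d(H_s\,d\vartheta).
\end{equation}

\begin{lemma}\label{RayLem}
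The functions $H_s$ are uniformly bounded and nonincreasing in $s$. Set $Z_e(\varphi) = \lim_{s\to\infty}c(e,H_s)$. If two rays satisfy $\varphi_s\leq\varphi'_s + \delta s + O(1)$, then $Z_e(\varphi)\geq Z_e(\varphi') - \delta$.
\end{lemma}
\begin{proof}
On the $\Omega$-orthogonal complement of the fibres, which is a complex line, \eqref{Coupling} equals $\del_sH_s\,ds\wedge d\vartheta$. The form $ds\wedge d\vartheta$ is negative and $\Omega\geq0$, so $\del_sH_s\leq0$. Each function $s\mapsto\varphi_s(x)$ is convex, with uniformly linear growth, so $\dot\varphi_s$ is bounded.

For the last claim fix $s_0$ and $\delta'>\delta$. A regularised maximum of $\varphi_s + C$ and $\varphi'_s + \delta's$ is again a ray. If $C$ is large it equals the first function for $s\leq s_0+1$, and it equals the second for $s\gg0$. Monotonicity along this ray gives $c(e,H_{s_0})\geq Z_e(\varphi') - \delta'$.
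\end{proof}

\section{Non-vanishing of section counts}\label{AlgSec}

In this Section $(\cX,\cL)$ is a normalised snc test configuration. We prove the following.

\begin{prop}\label{AlgProp}
There exist $d\leq0$ and $\alpha,\gamma\in QH$ with $S_d(\alpha,e_{\con}*\gamma)\neq0$.
\end{prop}

We will construct power series $G_l$, $l\geq0$, with nonnegative coefficients and with $G_0 = G_X$. A gluing argument gives a lower bound for their growth. If Proposition \ref{AlgProp} failed, the quantum connection would give an incompatible upper bound. Curve classes are taken up to numerical equivalence, and cohomological degrees are complex degrees.

\subsection{An auxiliary fibration}

Let $\cX^{\circ} = \pi^{-1}(\C)$. For $m\geq1$ set
\begin{equation*}
Y = Y_m = \{(\xi,b)\in\cX^{\circ}\times\C^m : (\pi(\xi),b)\neq0\}/\C^*,
\end{equation*}
for the diagonal action. This is a smooth projective variety with a birational morphism to $X\times\PP^m$. Over the chart $\C^m = \{\tau\neq0\}\subset\PP^m$ it is $X\times\C^m$, and over the other standard charts it is $\cX^{\circ}\times\C^{m-1}$. Let $i\colon F\cong X\to Y$ be the fibre over the origin $o\in\C^m$. The preimage of any line through $o$ is $Y_1 = \cX$, and this identifies the curve classes of $\cX$ and $Y$. The group of affine transformations of $\C^m$ acts on $Y$.

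The divisors $E$ and $\cD$ induce divisors on $Y$, denoted by the same letters. The class $\cL = -K_{Y/\PP^m} + \cD$ is ample over $\PP^m$. Let $h$ be the pullback of the hyperplane class, and choose $c_0\geq0$ such that $\cL + c_0h$ is ample on $Y_2$. Any curve in $Y_m$ is equivalent to an effective sum of $(\C^*)^m$-invariant curves. Each of these lies over a coordinate line, and hence in a copy of $Y_2$. So $\cL + c_0h$ is nef on every $Y_m$. We now \emph{fix} $m > n + c_0$. Then
\begin{equation*}
\cA := -K_Y + \cD = \cL + (m+1)h
\end{equation*}
is ample. Let $\T = \C^*$ act on $Y$ by scaling $\C^m$, with equivariant parameter $\lambda$.

\begin{lemma}\label{TwoPointLem}
If $h\cdot\sigma = 1$ and $\cD\cdot\sigma\leq0$, then the $\T$-equivariant invariant $\bra i_*\alpha,i_*\gamma\ket^Y_{\sigma}$ equals the ordinary invariant $\bra i_*\alpha,i_*\gamma\ket^{\cX}_{\sigma}$.
\end{lemma}
\begin{proof}
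We may assume that $\sigma$ is effective and that $\alpha,\gamma$ are homogeneous. For the full torus $(\C^*)^m$, the equivariant invariant is a homogeneous polynomial in $\lambda_1,\ldots,\lambda_m$ of degree
\begin{equation*}
\deg\alpha + \deg\gamma - n - (\cL-\cD)\cdot\sigma\leq n + c_0 < m.
\end{equation*}
Set $\lambda_j = 0$. The corresponding subtorus acts trivially on the copy of $\cX$ over the $j$-th axis. So we can move one insertion to a different fibre over this axis. A stable map $f$ of class $\sigma$ with marked points $p_1,p_2$ on these two fibres lies in $\cX$. The normal bundle $N$ of $\cX$ is $\pi^*\olo(1)^{m-1}$, and $f^*N(-p_1-p_2)$ has no cohomology. Hence the constrained obstruction theories for $\cX$ and $Y$ agree, and the polynomial specialises to the constant $\bra i_*\alpha,i_*\gamma\ket^{\cX}_{\sigma}$. Its difference with this constant is thus divisible by $\lambda_1\cdots\lambda_m$, so it vanishes.
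\end{proof}

\subsection{Descendants as weighted degrees}

Let $\V$ be an affine space whose coordinates have positive integer weights. For a closed subvariety $M\subset\V$ of pure dimension $k$ set
\begin{equation*}
\deg M = \lim_{R\to\infty}k!\,R^{-k}\dim\C[M]_{\leq R},
\end{equation*}
using the filtration by weighted degree. This is additive over irreducible components. If $M$ is irreducible and $f\neq0$ on $M$ has weighted degree at most $\delta$, then multiplication by $f$ shows that $\deg(M\cap\{f=0\})\leq\delta\deg M$. As in the unweighted case, we have the following facts.
\begin{itemize}
\item[$(B1)$] Polynomials of weighted degrees at most $\delta_1,\ldots,\delta_k$ have at most $\delta_1\cdots\delta_k\deg M$ isolated common zeros on $M$.
\item[$(B2)$] The components of codimension $j$ of the zero set in $M$ of any polynomials of weighted degree at most $\delta$ have total degree at most $\delta^j\deg M$.
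\item[$(B3)$] If $M$ is a weighted cone, the general fibre of a homogeneous system of parameters of degrees $\delta_1,\ldots,\delta_k$ has exactly $\delta_1\cdots\delta_k\deg M$ points. Moreover $[M] = z^{-k}\deg M\,[0]$ in the localised $\C^*$-equivariant Chow group of $\V$, where $z$ is the equivariant parameter.
\end{itemize}

All rational curves through a very general point of $Y$ are free (\cite{Kollar}, II.3.11). Using translations of $\C^m$, we can choose a point with this property of the form $p = (x_0,o)\in F$. Embed $X\subset\PP^N$ by a multiple of $-K_X$, so that $x_0 = [1:\cdots:1]$. For a curve class $\beta$ put
\begin{equation*}
l = l_{\beta} = h\cdot\beta, \qquad k_{\beta} = c_1(Y)\cdot\beta - ml.
\end{equation*}
The space $\Mor_{\beta}$ of maps $f\colon(\PP^1,\infty)\to(Y,p)$ of class $\beta$ is smooth of dimension $c_1(Y)\cdot\beta$, or empty. In a coordinate $w$ on the source, the projections of $f$ to $X$ and to $\PP^m$ are
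\begin{equation*}
u = [u_0(w):\cdots:u_N(w)], \qquad [a(w):b_1(w):\cdots:b_m(w)].
\end{equation*}
Here the $u_i$ are monic of the same degree, $a$ is monic of degree $l$, and $\deg b_i<l$.

Let $\V_{\beta}$ be the affine space of all tuples $(u_0,\ldots,u_N,a)$ of monic polynomials of these degrees. We give weight $i$ to symmetric functions of degree $i$ in the roots. The map $(u,a)\colon\C\to X\times\C$ has a unique lift $g\colon\C\to\cX^{\circ}$, and $E\cdot\beta = \deg g^*E$. So the class of $f$ does not depend on $b$, and the only condition on $b\in\C^{ml}$ is that $a,b_1,\ldots,b_m$ have no common root. Let $M_{\beta}\subset\V_{\beta}$ be the image of $\Mor_{\beta}$. Its closure $\overline{M}_{\beta}$ is a weighted cone of pure dimension $k_{\beta}$, and $\Mor_{\beta}\to\overline{M}_{\beta}\times\C^{ml}$ is injective with dense image. Set
\begin{equation*}
N_{\beta} = \deg\overline{M}_{\beta}\geq0.
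\end{equation*}
This is positive whenever $\Mor_{\beta}$ is nonempty.

The next Lemma uses Givental's map to the space of quasimaps \cite{Givental}. For flag varieties, the description of the $J$-function by equivariant volumes of spaces of based maps is due to Braverman \cite{Braverman}. A closely related positivity result for point descendants appears in \cite{Wu}.

\begin{lemma}\label{PositivityLem}
If $\beta\neq0$ and $\cD\cdot\beta = 0$, then the $\T$-equivariant descendants of $Y$ satisfy
\begin{equation*}
\Big\bra\frac{[p]}{z(z-\psi)}\Big\ket^Y_{\beta} = \frac{N_{\beta}}{z^{k_{\beta}}\prod_{i=1}^{l}(\lambda+iz)^m}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\cG$ be the stack of genus zero stable maps to $Y\times\PP^1$ of class $(\beta,1)$ which have no bubble over $\infty$ and take the value $p$ there. It has virtual dimension $c_1(Y)\cdot\beta$. It carries actions of $\T$ and of the group $\C^*$ scaling $w$. The fixed locus of the latter is the fibre over $p$ of $\overline{\cM}_{0,1}(Y,\beta)\to Y$, and its virtual normal bundle has Euler class $z(z-\psi)$.

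Givental's maps for $\PP^N$ and $\PP^m$ give an equivariant morphism $\Gamma\colon\cG\to\V_{\beta}\times\C^{ml}$. It multiplies the polynomials of the main component by $\prod_i(w-w_i)^{\delta_i}$, where $w_i$ are the positions of the bubble trees and $\delta_i$ their degrees in the relevant projective space. The morphism $\Gamma$ is proper. Indeed, a limit of points of $\cG$ whose images converge could only acquire a bubble over $\infty$ which is contracted to $(x_0,o)$ in $X\times\PP^m$, and $Y\to X\times\PP^m$ is an isomorphism over that point. By virtual localisation \cite{GP}, $\Gamma_*[\cG]^{\mathrm{vir}}$ is the left hand side of our formula times $[0]$. The weights on $\C^{ml}$ are $\lambda+iz$ for $1\leq i\leq l$, each with multiplicity $m$. So by $(B3)$ it is enough to show
\begin{equation*}
\Gamma_*[\cG]^{\mathrm{vir}} = [\overline{M}_{\beta}\times\C^{ml}].
\end{equation*}
The open subset $\Mor_{\beta}\subset\cG$ is unobstructed. Thus we only need to check that its complement has image of dimension less than $c_1(Y)\cdot\beta$.

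Consider a stable map with main component $f_0$ of class $\beta_0$, and with at least one bubble tree. Write $\beta_1,\beta_2,\ldots$ for the classes of the trees. There are finitely many possibilities for these classes, and once they are fixed the image under $\Gamma$ is determined by $f_0$ and the positions $w_i$. The map $f_0$ passes through $p\notin\operatorname{Supp}\cD$. So it varies in a space of dimension $c_1(Y)\cdot\beta_0\leq\cA\cdot\beta_0$.

Let $Z\subset Y$ be the closed set swept out by rational curves of $\cA$-degree less than $2$. Rational curves through $p$ are free, so $p\notin Z$. If $\cA\cdot\beta_i<2$, then $w_i$ lies in the finite set $f_0^{-1}(Z)$. Hence the image has dimension at most
\begin{equation*}
\cA\cdot\beta_0 + \tfrac12\sum_{i\geq1}\cA\cdot\beta_i < \cA\cdot\beta = c_1(Y)\cdot\beta.\qedhere
\end{equation*}
\end{proof}

\subsection{Growth estimates}

For $l\geq0$ define
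\begin{equation*}
G_l(t) = \sum_{k \geq 0} g_{l,k}\,t^k = \sum_{\cD\cdot\beta = 0,\ h\cdot\beta = l}N_{\beta}\,t^{k_{\beta}}.
\end{equation*}
Each coefficient is a finite sum, because $\cA\cdot\beta = k_{\beta} + ml$. Curves through $p$ with $l=0$ lie in $F$, so $G_0 = G_X$ by Lemma \ref{PositivityLem}.

\begin{lemma}\label{GluingLem}
There are an integer $j\geq1$ and constants $c_l>0$ such that
\begin{equation*}
g_{l+1,\,k+j+1}\geq c_l\,(k+1)^{-j}\,g_{l,k} \qquad\text{for all } k, l\geq0.
\end{equation*}
\end{lemma}

It is essential that the loss is $(k+1)^{-j}$, although the dimension increases by $j+1$.

\begin{proof}
Choose a formal section of $\cX$ at $\tau=0$ through a point of $E_0$ at which $\pi$ is smooth. Since $X$ is rationally connected, there is a nonconstant map $u\colon(\PP^1,\infty)\to(X,x_0)$ which agrees with the projection of this section to any prescribed finite order \cite{HT}. If the order is large, the lift of the graph of $u$ to $\cX$ meets $\cX_0$ at the same point. This gives a class $\beta'$ with $l_{\beta'} = 1$, $\cD\cdot\beta' = 0$ and $N_{\beta'}>0$. Affine reparametrisations move $u$ in a two-dimensional family, so $j := k_{\beta'} - 1\geq1$.

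Let $\beta$ be a class with $\cD\cdot\beta = 0$ and $N_{\beta}>0$. Write $k = k_{\beta}$ and $l = l_{\beta}$. The case $\beta = 0$ is covered by $N_{\beta'}>0$, so suppose $\beta\neq0$; then $k\geq1$. It is enough to prove
\begin{equation}\label{Supermult}
N_{\beta}N_{\beta'}\leq(l+1)\Big(\frac{k+j}{k}\Big)^{k}\Big(\frac{k+j}{j}\Big)^{j}N_{\beta+\beta'}.
\end{equation}

Choose a homogeneous system of parameters $F_1,\ldots,F_k$ on $\overline{M}_{\beta}$. Write $(u',a')$ for points of $\overline{M}_{\beta'}$. The weight one function $a'(0)$ vanishes on no component, by translation invariance. So we can choose a homogeneous system of parameters $a'(0),F'_1,\ldots,F'_j$ on $\overline{M}_{\beta'}$. Let $\delta$ be the product of the degrees of all the $F_i$ and $F'_i$. By $(B3)$, a general fibre of
\begin{equation}\label{ProductSystem}
(F,\,a'(0),\,F')\colon\overline{M}_{\beta}\times\overline{M}_{\beta'}\to\C^{k+j+1}
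\end{equation}
consists of $\delta N_{\beta}N_{\beta'}$ nondegenerate points. They have a smooth neighbourhood $U$ which lifts holomorphically to $\Mor_{\beta}\times\Mor_{\beta'}$.

We now glue. Blow up $\PP^1\times\C^2$ along $\{w=\eps_1=0\}$ and $\{w-1=\eps_2=0\}$. The fibre $C$ over the origin has a main component and two bubbles, with coordinates $w/\eps_1$ and $(w-1)/\eps_2$. A point of $U$ gives a map $f\colon C\to Y$ which is constant, equal to $p$, on the main component. By freeness $H^1(C,f^*T_Y(-\infty)) = 0$. So, after shrinking $U$, these maps deform over a neighbourhood of the origin in $\C^2$, holomorphically in $U$, keeping the value $p$ at $\infty$. Set $\eps_1 = \eta^j$ and $\eps_2 = \eta^k$. For small $\eta\neq0$ we obtain holomorphic maps
\begin{equation*}
\mathrm{gl}_{\eta}\colon U\to M_{\beta+\beta'}.
\end{equation*}
The roots of the glued polynomials $u_i$, $a$ are the preimages of divisors in $Y$ which miss $p$. So they have the form
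\begin{equation}\label{Roots}
\eps_1(\xi+o(1)), \qquad 1+\eps_2(\xi'+o(1)),
\end{equation}
where $\xi$ and $\xi'$ run over the roots of the corresponding polynomials of the two factors.

The power sums $\sum\xi^i$ and $\sum\xi'^i$ are homogeneous coordinates on $\V_{\beta}$ and $\V_{\beta'}$. We approximate them by functions of controlled degree on $\V_{\beta+\beta'}$. Put
\begin{equation*}
P_i(w) = \int_0^w i\,v^{i-1}(1-v)^{\lfloor ij/k\rfloor}\,dv.
\end{equation*}
This has degree at most $i(k+j)/k$. Moreover $P_i(w) = w^i(1+O(w))$, and $P_i - P_i(1)$ vanishes at $1$ to order greater than $ij/k$. Consider one of the glued polynomials, and let $\nu$ be the number of its roots of the second kind in \eqref{Roots}. As $\eta\to0$ we have
\begin{equation*}
\eps_1^{-i}\Big(\sum_{\text{roots } w}P_i(w) - \nu P_i(1)\Big)\longrightarrow\sum\xi^i.
\end{equation*}
The left hand side is a polynomial on $\V_{\beta+\beta'}$ of weighted degree at most $i(k+j)/k$. Exchanging the roles of the factors, $\sum\xi'^i$ is a limit of polynomials of weighted degree at most $i(k+j)/j$. Finally, for the glued polynomial $a$ we have $a(1)/\eps_2\to a'(0)$, and $a(1)$ has weighted degree at most $l+1$.

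Substitute these approximations in $F$ and $F'$, and replace the middle entry of \eqref{ProductSystem} by $a(1)/\eps_2$. We get polynomial maps $\overline{M}_{\beta+\beta'}\to\C^{k+j+1}$ whose compositions with $\mathrm{gl}_{\eta}$ converge to \eqref{ProductSystem}, locally uniformly on $U$. For small $\eta$, all fibres near the chosen one therefore contain at least $\delta N_{\beta}N_{\beta'}$ points, which are distinct by \eqref{Roots}. Since $\dim\overline{M}_{\beta+\beta'} = k+j+1$, a general fibre is finite. Now $(B1)$ gives \eqref{Supermult}.
\end{proof}

Iterating Lemma \ref{GluingLem} and comparing coefficients, we find
\begin{equation}\label{LowerGrowth}
t^{\,l-l'}\,\del_t^iG_{l'}(t)\leq C\,\del_t^{\,i+(l-l')j}G_l(t) \qquad\text{for } t>0,\ l'\leq l,
\end{equation}
with $C$ independent of $t$.

\begin{lemma}\label{ConcentrationLem}
Each $G_l$ is entire. For each $l$ there is a sequence $t\to+\infty$ along which $\del_t^iG_l(t)/G_l(t)\to T^i$ for every $i\geq0$.
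\end{lemma}
\begin{proof}
Fix $l$; constants may depend on it. We first show that $\limsup t^{-1}\log G_l(t) = T$.

Let $\beta$ contribute to $G_l$, and let $\bar\beta$ be its projection to $X$, regarded as a class in $F$. Then $M_{\beta}\subset M_{\bar\beta}\times\C^l$, where $\C^l$ is the space of polynomials $a$. The class $\beta$ is determined by $\bar\beta$ and the numbers $E\cdot\beta\in\{0,\ldots,l\}$. In particular $|k_{\beta}-k_{\bar\beta}|\leq C$.

The variety $\cX^{\circ}$ is the blowup of $X\times\C$ in an ideal containing a power of $\tau$. Near a root of $a$, the lift $g$ is given by ratios of pullbacks of generators of this ideal, and the least vanishing order of these pullbacks is bounded in terms of $l$. So there is $\nu$, depending only on $l$, such that the numbers $\deg g^*E$ are constructible functions of $a$ and of the remainders $u_i \bmod a^{\nu}$. The coefficients of these remainders are polynomials on $\V_{\beta}$ of weighted degree at most $\deg u_i\leq Ck_{\bar\beta}$.

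Decompose the level sets of these constructible functions into finitely many locally closed sets, independently of $\beta$. Note that $M_{\bar\beta}$ is open in its closure. Hence each component of $\overline{M}_{\beta}$ is a component, of bounded codimension, of one of a bounded number of subsets of $\overline{M}_{\bar\beta}\times\C^l$ defined by equations of weighted degree at most $C(k_{\bar\beta}+1)$. By $(B2)$,
\begin{equation*}
N_{\beta}\leq C(k_{\bar\beta}+1)^CN_{\bar\beta}.
\end{equation*}
So $G_l$ is entire, with $\limsup t^{-1}\log G_l(t)\leq T$. The opposite inequality follows from \eqref{LowerGrowth} with $l'=0$.

Choose a sequence $t\to+\infty$ realising the upper limit, and regard $k$ as a random variable with law $g_{l,k}t^k/G_l(t)$. For every fixed real $\theta$, along this sequence,
\begin{equation*}
\mathbb{E}\big[\exp(\theta(k-Tt))\big] = \frac{G_l(t\exp\theta)}{G_l(t)\exp(\theta Tt)}\leq\exp\big(tT(\exp\theta-1-\theta)+o(t)\big).
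\end{equation*}
Given $\delta>0$, apply Markov's inequality with small $\theta$ of both signs. For some $c>0$ and all large $t$ in the sequence, we get $\mathbb{P}(|k/t-T|>x)\leq2\exp(-ctx)$ for every $x\geq\delta$. So the moments of $k/t$ converge to the powers of $T$. This proves the claim, as $\del_t^iG_l/G_l = \mathbb{E}[k(k-1)\cdots(k-i+1)/t^i]$.
\end{proof}

\subsection{Application of the quantum connection}

\begin{proof}[Proof of Proposition \ref{AlgProp}]
Suppose for a contradiction that $S_d(\alpha,e_{\con}*\gamma) = 0$ for all $d\leq0$ and all $\alpha,\gamma$. Choose a polynomial $\chi$ with $\chi(T) = 1$ and $\chi(c_1(X)*) = e_{\con}*$. This is possible whether or not $T$ is an eigenvalue.

\emph{Step 1: the quantum connection of $Y$.} We use $\T$-equivariant small quantum cohomology, specialised at $\lambda = 1$. By localisation,
\begin{equation*}
V := H^{\ev}_{\T}(Y,\C)/(\lambda-1) = V'\oplus V'', \qquad V' = i_*H^{\ev}(X,\C), \qquad V'' = \ker i^*.
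\end{equation*}
This decomposition is orthogonal, and $i_*$ is an isometry onto $V'$. Let $\pr$ be the projection to $V'$. Lift $h$ and $\kappa = c_1(Y) - mh$ to equivariant classes with $h|_F = 0$ and $\kappa|_F = c_1(X)$. All fixed components other than $F$ lie over the hyperplane $\{\tau=0\}$, where $h$ has nonzero weight. So $B_0 = h\,\cup$ vanishes on $V'$ and is invertible on $V''$.

Specialise the Novikov variables to
\begin{equation*}
Q^{\beta} = q^{\kappa\cdot\beta}\,y^{h\cdot\beta}\,\eps^{\cD\cdot\beta}.
\end{equation*}
The exponents determine $\cA\cdot\beta$, so each monomial comes from finitely many effective classes. Fix an integer $\nu > 0$ with $\nu\cD$ integral. For degree reasons, only classes with $c_1(Y)\cdot\beta\leq\dim Y+1$ contribute to the operators $h*$ and $\kappa*$. Such classes have $\cD\cdot\beta\geq\cA\cdot\beta-\dim Y-1$. Hence
\begin{equation*}
\nabla_y = zy\del_y + h*, \qquad \nabla_q = z\del_q + q^{-1}\kappa*
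\end{equation*}
act on $V_{\Lambda} = V\otimes\C[q^{\pm1},y,z](\!(\eps^{1/\nu})\!)$. They commute, by flatness of the quantum connection. Define
\begin{equation*}
\Pi(\alpha) = \alpha|_p + \sum_{\beta\neq0}Q^{\beta}\Big\bra\alpha,\frac{[p]}{z-\psi}\Big\ket^Y_{\beta},
\end{equation*}
extended linearly over $z$, $q^{\pm1}$ and Novikov series. The divisor equation and the topological recursion relation give the quantum differential equations \cite{Givental}
\begin{equation}\label{QDE}
\Pi\circ\nabla_y = zy\del_y\circ\Pi, \qquad \Pi\circ\nabla_q = z\del_q\circ\Pi.
\end{equation}
At $y=0$ we have $\Pi(\alpha) = \Pi^X(i^*\alpha)$, where $\Pi^X$ is the analogous series for $X$. It does not involve $\eps$. By the string equation and Lemma \ref{PositivityLem}, the coefficient of $y^l\eps^0$ in $\Pi(1)$ is
\begin{equation}\label{UnitCoefficient}
G_l(q/z)\prod_{i=1}^l(1+iz)^{-m}.
\end{equation}

Write $h* = B_0 + yB_1 + O(y^2)$. At $y=0$ the operator $\kappa*$ preserves $V'$, and acts there as quantum multiplication by $c_1(X)$ with Novikov variable $q$. So $\chi(q^{-1}\kappa*)|_{y=0}$ acts on $V'$ as a self-adjoint projector $e_q$, the conjugate of $e_{\con}*$ by the grading operator $q^{\deg}$. For $d\leq0$ and homogeneous $\alpha,\gamma$, Lemma \ref{TwoPointLem} shows that the coefficient of $\eps^d$ in $(e_q\pr B_1i_*\alpha,\,i_*\gamma)$ is
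\begin{equation*}
q^{\deg\alpha+\deg\gamma-n+1}\,S_d(\alpha,e_{\con}*\gamma).
\end{equation*}
By our assumption, therefore,
\begin{equation}\label{Hypothesis}
e_q\pr B_1\pr \quad\text{is divisible by } \eps^{1/\nu}.
\end{equation}

\emph{Step 2: divisibility by $z$.} Let $r$ be the characteristic polynomial of $B_0|_{V''}$, scaled so that $r(0)=1$. Set $\Xi(x) = x\,r(x)^2$. We have $r(B_0) = \pr$ and $B_0r(B_0) = 0$. Thus $\Xi(B_0) = 0$, and by the Leibniz rule applied to $r(x)\,x\,r(x)$, the derivative of $\Xi$ at $B_0$ in a direction $B$ is $\pr B\pr$.

For $i\geq0$ put $O_i = \chi(\nabla_q)\,\Xi(\nabla_y-iz)$. Since $\Xi(B_0)=0$, this operator maps $y^iV_{\Lambda}$ to $y^{i+1}V_{\Lambda}$. Expanding in $y$ and $z$ gives
\begin{equation}\label{Expansion}
O_i = z\,e_q\,(y\del_y-i)\pr + y\,e_q\pr B_1\pr + O_i'.
\end{equation}
Here $O_i'$ raises the total degree in $(y,z)$ by at least $2$, and lowers the exponent of $\eps$ by at most a constant $C$ independent of $i$.

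Choose $c>0$ so small that $2(1-c) - C\nu c\geq1$. Define a valuation on $V_{\Lambda}$ by taking the minimum over monomials of
\begin{equation*}
\val(q^kz^iy^l\eps^d) = i + (1-c)l + \nu cd.
\end{equation*}
By \eqref{Hypothesis}, each of the three terms in \eqref{Expansion} raises $\val$ by at least $1$. It follows that
\begin{equation*}
O_{l-1}\cdots O_0(1) = y^l\alpha_l + O(y^{l+1}), \qquad \val(\alpha_l)\geq cl,
\end{equation*}
with $\alpha_l$ independent of $y$. So the coefficient $\alpha_{l,0}\in V[q^{\pm1},z]$ of $\eps^0$ in $\alpha_l$ is divisible by $z^{\lceil cl\rceil}$. Apply $\Pi$ and extract the coefficient of $y^l\eps^0$. By \eqref{QDE} and \eqref{UnitCoefficient},
\begin{equation}\label{PeriodIdentity}
l!\,z^l\prod_{i=1}^l\frac{r(iz)^2}{(1+iz)^m}\cdot\big(\chi(\del_t)^lG_l\big)(q/z) = \Pi^X(i^*\alpha_{l,0}).
\end{equation}

\emph{Step 3: comparison of growth.} For homogeneous $\gamma\in H^{\ev}(X)$, the series $\Pi^X(\gamma)$ is $z^{\deg\gamma}$ times a power series in $q/z$. So we can set $q=1$, $z=1/t$, and read \eqref{PeriodIdentity} in $\C(\!(t)\!)$. Let $\olo\subset\C(t)$ be the local ring at $t=\infty$. Let $\cM\subset\C(\!(t)\!)$ be the finitely generated $\olo$-module spanned by the series $\Pi^X(\gamma)$. Let $\cN$ be the $\C(t)$-span of all the $\del_t^iG_l$. Then \eqref{PeriodIdentity} says that
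\begin{equation*}
\chi(\del_t)^lG_l\in t^{\,l-\lceil cl\rceil}\,(\cM\cap\cN).
\end{equation*}
The ring $\olo$ is Noetherian, so $\cM\cap\cN$ is finitely generated. Thus there is $l_0$ with
\begin{equation*}
\cM\cap\cN\subset t^{l_0}\sum_{i,\,l'\leq l_0}\olo\cdot\del_t^iG_{l'}.
\end{equation*}
Put $f = \sum_{i,\,l'\leq l_0}\del_t^iG_{l'}$. All its summands are nonnegative for $t>0$, and $f\geq1$ there. So for every $l$ we have
\begin{equation*}
\big(\chi(\del_t)^lG_l\big)(t) = O\big(t^{(1-c)l+l_0}f(t)\big) \qquad\text{as } t\to+\infty.
\end{equation*}

On the other hand, let $l\geq l_0$ and let $t\to+\infty$ along the sequence of Lemma \ref{ConcentrationLem}. Then $\chi(\del_t)^lG_l/G_l\to\chi(T)^l = 1$, and every derivative of $G_l$ is $O(G_l)$. By \eqref{LowerGrowth},
\begin{equation*}
t^{\,l-l_0}f(t) = O(G_l(t)) = O\big(t^{(1-c)l+l_0}f(t)\big).
\end{equation*}
This is impossible when $cl>2l_0$.
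\end{proof}

\section{Application to Floer theory}\label{FloerSec}

\subsection{Holomorphic sections and the reduced action}\label{CapsSec}

Let $(\cX,\cL)$ still be a normalised snc test configuration. Choose an $S^1$-invariant K\"ahler form $\Omega$ on $\cX$ in the class of $\cL$ plus a multiple of the fibre at infinity. Over $\C$ it is the curvature of a smooth invariant metric on $\cL$. So it gives a compatible ray $\varphi$, defined for all $s\in\R$. We trivialise $\cX$ over $\C^*$ using $f_s$, so that \eqref{Coupling} holds. This is radial symplectic parallel transport. It extends smoothly over $\tau=\infty$, where the circle action is trivial on the fibre.

A \emph{Floer datum} is a family $(K_s,J_s)$ of Hamiltonians and $\omega_0$-compatible almost complex structures, which may also depend on $\vartheta$. It defines a form $\Omega_K = \omega_0 + d(K_s\,d\vartheta)$. It also defines an almost complex structure on the total space, which equals $J_s$ on the fibres, preserves their $\Omega_K$-orthogonal complements, and makes $\pi$ holomorphic. Its holomorphic sections $u$ are the solutions of Floer's continuation equation (see \cite{MS}, Chapter 8). If $\del_sK_s\leq0$, then $u^*\Omega_K$ dominates the Floer energy density, and we write $\cE(u) = \int u^*\Omega_K\geq0$. As $\Omega$ has type $(1,1)$, the complex structure of $\cX$ comes from a datum with $K_s = H_s$. We call this the \emph{integrable datum}.

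Fix $s_0$, $\delta>0$, and a nondegenerate Hamiltonian $K$ with $H_{s_0}<K<H_{s_0}+\delta$. Choose a datum which is a regular Floer pair $(K,J)$ for $s\leq s_0$, is integrable for $s\geq s_0+1$, and has $\del_sK_s<0$ in between. The corresponding structures extend across $\cX_0$.

By a \emph{cap} we mean a holomorphic section of $\cX$ over $\C$ with finite energy. A cap is asymptotic to an orbit of $K$ as $s\to-\infty$. It meets exactly one component of $\cX_0$, at a point where $\pi$ is a submersion. Hamiltonian perturbations give arbitrary inhomogeneous terms at any given point of a section. So after a small generic perturbation of $K_s$ over a compact part of $(s_0,s_0+1)$, preserving monotonicity, all caps are regular. In particular they have nonnegative index.

\begin{lemma}\label{IndexLem}
A cap $u$ which meets $E$ and is asymptotic to $x$ satisfies
\begin{equation*}
\cE(u) - \tfrac12\ind(u) = \act(x) + d_E.
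\end{equation*}
Its index has the parity of $x$.
\end{lemma}
\begin{proof}
Let $\bar u$ be the image of $u$ in $X\times\C$. Cut off $\Phi$ to zero near $\tau=0$. This replaces $\Omega_K$ by a closed, fibrewise symplectic form $\Omega'$ on $X\times\C$, for which $\bar u$ is an ordinary capping of $x$. By Stokes' theorem and the definition of the reduced action, $\act(x) = \int\bar u^*\Omega' - \frac12\ind(\bar u)$.

Near $\cX_0$ we have $\Omega = \omega + dd^c\Phi + \sum_{E'}\phi(v_{E'})[E']$ as currents. Therefore $\cE(u) = \int\bar u^*\Omega' + \phi(v_E)$. The differential of $\cX\to X\times\PP^1$ maps the vertical tangent bundle along $u$ to that along $\bar u$. It is an isomorphism for $\tau\neq0$, and its determinant vanishes to order $A_X(v_E)$ at $\tau=0$. Therefore $\ind(u) = \ind(\bar u) - 2A_X(v_E)$. We conclude by \eqref{sncFormula}.
\end{proof}

\subsection{Bounds for spectral invariants}

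\begin{prop}\label{UpperProp}
The ray above satisfies $Z_e(\varphi)\leq n$.
\end{prop}
\begin{proof}
Write $Z = Z_e(\varphi)$, and choose $s_0$ so large that $c(e,K)<Z+2\delta$. Fix a cycle in $CF_{2n}(K)$ representing $e$, all of whose orbits have action less than $Z+2\delta$.

For $s_1>s_0+1$ modify our datum in the region $s>s_1$. We do this monotonically and generically, so that for $s\geq s_1+1$ it is a regular pair with Hamiltonian $K'$, where $H_{s_1+1}-\delta<K'<H_{s_1+1}$. Then $c(e,K')>Z-\delta$. The continuation map sends our cycle to a cycle representing $e$, and this must contain an orbit of action greater than $Z-\delta$. The energy of a continuation trajectory is the difference of the actions at its ends. So there is a trajectory of energy less than $3\delta$, starting at an orbit $x$ of $K$ with
\begin{equation*}
\act(x)+n>Z-\delta.
\end{equation*}

Let $s_1\to\infty$ along a sequence for which $x$ is fixed. By Gromov-Floer compactness, and after discarding bubbles, we obtain a chain of Floer trajectories from $x$ to some orbit $x'$, and a holomorphic section $u$ over $\C^*$ asymptotic to $x'$. Their total energy is at most $3\delta$. Near $\tau=0$, the section $u$ is a holomorphic map of finite area to the compact K\"ahler manifold $(\cX,\Omega)$. So it extends to a cap.

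All these curves have nonnegative index, and every $d_E$ is nonnegative. Adding \eqref{TrajectoryFormula} and Lemma \ref{IndexLem} gives $\act(x)\leq3\delta$. Hence $Z<n+4\delta$, and $\delta$ is arbitrary.
\end{proof}

For the opposite bound, let $\Theta(x)$ be the signed count of caps of index zero which are asymptotic to $x$ and meet a component with $d_E=0$.

\begin{prop}\label{CocycleProp}
The counts $\Theta(x)$ are finite, and they define a linear map $\Theta\colon CF_{2n}(K)\to\C$ which vanishes on boundaries. We have $S_d=0$ for $d<0$, and the induced map on $HF_{2n}(K)\cong QH$ satisfies $\Theta(\alpha*\gamma) = S_0(\alpha,\gamma)$.
\end{prop}
\begin{proof}
Consider a sequence of caps of index $\iota\in\{0,1\}$, asymptotic to a fixed orbit and meeting components with $d_E=0$. Their energy is constant by Lemma \ref{IndexLem}. A subsequence converges to a cap $u$ meeting some component $E'$, together with Floer trajectories $v_i$ and spheres in the fibres. Some spheres may lie in $\cX_0$. Let $b\geq0$ be the total area of the spheres. Conservation of energy, Lemma \ref{IndexLem} and \eqref{TrajectoryFormula} give
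\begin{equation*}
\iota - \ind(u) - \sum_i\ind(v_i) = 2(d_{E'}+b).
\end{equation*}
The left hand side is an even integer which is at most $1$. So $d_{E'}=b=0$, and there are no spheres. For $\iota=0$ this gives finiteness. For $\iota=1$ the only possible degeneration is the breaking of one trajectory of index one, and the usual gluing theorem gives $\Theta\circ\del=0$.

Next we close up the fibration. Keep the pair $(K,J)$ on a long neck $-R\leq s\leq s_0$, and use a generic PSS datum over the remaining disc around $\tau=\infty$. The resulting almost complex structure on $\cX$ is integrable near $\cX_0$, is fibrewise compatible with $\Omega$, and makes $\pi$ holomorphic. So it is tamed by the K\"ahler form $\Omega + C\pi^*\omega_{FS}$ for large $C$. By linearity we may take $\alpha,\gamma$ to be homogeneous classes represented by generic submanifolds of the fibres over two points of that disc.

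Let $\sigma$ be a section class with $\cD\cdot\sigma\leq0$, for which the constrained problem has virtual dimension zero. Write $c_1^v = \cL-\cD$ for the vertical first Chern class. Take a stable curve of class $\sigma$ meeting the constraints, and delete its bubbles in $\cX_0$. The remaining curve has some class $\sigma'$, and its section component meets some $E$. Since $\cL$ is relatively ample,
\begin{equation*}
c_1^v\cdot\sigma' = \cL\cdot\sigma' - d_E\leq\cL\cdot\sigma - \cD\cdot\sigma = c_1^v\cdot\sigma.
\end{equation*}
Equality holds only if nothing was deleted and $d_E=\cD\cdot\sigma=0$. The remaining curve still meets the constraints, and its bubbles lie in monotone fibres. The usual dimension count for monotone fibrations (\cite{MS}, Chapter 8) shows that it must be a section, and that equality must hold. This count only needs regularity of sections and genericity in the two marked fibres, since bubbles in other fibres can be discarded.

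So the constrained moduli space is empty if $\cD\cdot\sigma<0$. If $\cD\cdot\sigma=0$ it is a finite set of regular sections, whose signed count is the symplectic Gromov-Witten invariant. This agrees with the algebraic one \cite{LiTian, Siebert}. In particular $S_d=0$ for $d<0$.

Finally let $R\to\infty$. The same index estimates exclude bubbling and additional breaking. By gluing, the sections counted by $S_0(\alpha,\gamma)$ correspond to pairs made of a cap counted by $\Theta$ and a rigid constrained PSS solution, with the same asymptotic orbit. These PSS solutions define a Floer cycle representing $\alpha*\gamma$ (\cite{MS}, Chapter 12). This gives the last claim.
\end{proof}

\begin{cor}\label{LowerCor}
The ray above satisfies $Z_e(\varphi)\geq0$.
\end{cor}
\begin{proof}
By Propositions \ref{AlgProp} and \ref{CocycleProp}, there is $\alpha\in e_{\con}*QH$ with $\Theta(\alpha)\neq0$. So every cycle representing $\alpha$ contains an orbit $x$ with $\Theta(x)\neq0$. By Lemma \ref{IndexLem}, such an orbit has $\act(x)\geq0$. Thus $c(\alpha,K)\geq n$. Since $\alpha*e=\alpha$, we get
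\begin{equation*}
n\leq c(\alpha,K)\leq c(\alpha,0)+c(e,K)\leq n+c(e,H_{s_0})+\delta.
\end{equation*}
Here $s_0$ and $\delta$ are arbitrary.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{MainThm}, \ref{SectionsThm} and \ref{SkeletonThm}}\label{CompletionSec}

\begin{proof}[Proof of Theorem \ref{SectionsThm}]
Adding a multiple of $\cX_0$ to $\cL$ shifts $d$ and $L^{\NA}$ by the same amount. So we may assume that $(\cX,\cL)$ is normalised, and then apply Propositions \ref{AlgProp} and \ref{CocycleProp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Two rays compatible with the same test configuration differ by a bounded function, so they have the same $Z_e$ by Lemma \ref{RayLem}. Undoing the normalisation in Proposition \ref{UpperProp} and Corollary \ref{LowerCor}, we see that rays compatible with snc test configurations satisfy
\begin{equation}\label{sncBounds}
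-L^{\NA}\leq Z_e\leq-L^{\NA}+n.
\end{equation}

Now let $(\cX,\cL)$ and $\varphi$ be arbitrary. We use equivariant semistable reduction (see \cite{LiXu}). For $k$ in an unbounded set $I$, the base change of $\cX$ by $\tau\mapsto\tau^k$ is dominated by a smooth test configuration $\cX'$ which also dominates $X\times\PP^1$, and whose central fibre is reduced with simple normal crossings. Let $\cL'$ be the pullback of $\cL$. The ray $\varphi^{(k)}_s = \varphi_{ks}$ is compatible with $(\cX',\cL')$, and its Hamiltonians are $kH_{ks}$.

Choose a relatively ample extension $\cL''$ of $-K_X$ to $\cX'$. For small rational $\eta>0$, the polarisation $\cL_{\eta} = (1-\eta)\cL'+\eta\cL''$ gives an snc test configuration. A ray compatible with it differs from $\varphi^{(k)}$ by at most $C\eta s+O(1)$, with $C$ independent of $\eta$. Also $L^{\NA}(\cX',\cL_{\eta})\to kL^{\NA}(\cX,\cL)$ as $\eta\to0$, since the functions $\phi$ converge uniformly. So Lemma \ref{RayLem} and \eqref{sncBounds} give
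\begin{equation*}
-kL^{\NA}(\cX,\cL)\leq\inf_s c(e,kH_s)\leq-kL^{\NA}(\cX,\cL)+n \qquad\text{for } k\in I.
\end{equation*}
Using \eqref{Fekete}, we conclude that
\begin{equation*}
\zeta_e(H) = \inf_s\zeta_e(H_s) = \inf_{k\in I}\,\inf_s\frac{c(e,kH_s)}{k} = -L^{\NA}(\cX,\cL),
\end{equation*}
for both $e=1$ and $e=e_{\con}$. The formula for the Ding invariant follows from \eqref{MeanValue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SkeletonThm}]
We may assume that $-rK_X$ is globally generated. Let $\cX$ be the normalised blowup of $X\times\PP^1$ in the ideal $(\varsigma,\tau^r)$. Let $\cL$ be $-K_X$ minus $\frac1r$ times the exceptional Cartier divisor. This is a semiample test configuration with $\phi(v) = -\min\{v(\Delta),1\}$. Rescaling valuations, we find
\begin{equation*}
-L^{\NA}(\cX,\cL) = \sup_v\big(\min\{v(\Delta),1\}-A_X(v)\big) = \max\{0,\,1-\lct(X,\Delta)\}.
\end{equation*}
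Choose a smooth convex function $g\colon\R\to\R$, bounded below, with $g'>0$ and with $g(x)=x$ for $x\geq1$. Then $\varphi_s = g(\rho-s)-\rho$ extends smoothly over $\Delta$ and is a ray. It equals $\max\{-\rho,-s\}+O(1)$, so it is compatible with $(\cX,\cL)$. We have $-\dot\varphi_s = g'(\rho-s)$.

Let $\Psi^{\theta}$ be the Liouville flow on $X\setminus\Delta$. Up to a constant rescaling of time, it is the gradient flow of $\rho$. The map
\begin{equation*}
\Psi_s(x) = \Psi^{\log g'(\rho(x)-s)}(x)
\end{equation*}
is the identity near $\Delta$, and it pulls back $d^c\rho$ to $g'(\rho-s)\,d^c\rho$. So it extends to a local symplectomorphism $(X,\omega_s)\to(X,\omega)$. This is a symplectomorphism, because $X$ is compact and simply connected.

Set $R_s = -\dot\varphi_s\circ\Psi_s^{-1}$. For $x\notin\Delta$, the number $\theta = -\log R_s(x)$ is the unique solution of
\begin{equation*}
\exp(-\theta) = g'\big(\rho(\Psi^{\theta}(x))-s\big).
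\end{equation*}
The right hand side is nondecreasing in $\theta$, and decreases to $0$ as $s\to\infty$ for fixed $\theta$. So the solution increases to the existence time of the trajectory of $x$. In other words $R_s$ decreases to $R_{\Delta}$. Now $\zeta_e(R_s) = \zeta_e(H_s)$, and Theorem \ref{MainThm} gives $\zeta_e(R_{\Delta}) = -L^{\NA}(\cX,\cL)$, as required.

By the {\L}ojasiewicz gradient inequality, $|d\rho|\geq c\exp(c\rho)$ near $\Delta$ for some $c>0$. So the time needed to reach $\Delta$ tends to zero uniformly near $\Delta$, and $R_{\Delta}$ is continuous. If the skeleton $\Sigma$ is superheavy then $\zeta(R_{\Delta})\leq0$, so $(X,\Delta)$ is log canonical. Conversely, suppose that $\zeta(R_{\Delta})=0$. For a continuous function $F$ and $\delta>0$ there is $C>0$ with $F\leq\max_{\Sigma}F+\delta+CR_{\Delta}$. Since $\zeta$ is monotone and positively homogeneous, $\zeta(F)\leq\max_{\Sigma}F+\delta$. Thus $\Sigma$ is superheavy.
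\end{proof}

\end{document}
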